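# Exponential mixing implies the central limit theorem and exponential large deviations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every exponentially mixing, volume-preserving $C^{1+\alpha}$ map of a closed manifold satisfies the central limit theorem, the weak invariance principle, exponential large deviation bounds and the Poisson law for visits to small balls. Only decay of pair correlations is assumed. This settles two implications left open by Dolgopyat, Dong, Kanigowski and Nándori. The invariance principle also holds for all exponentially mixing SRB measures and absolutely continuous measures. We show that it can fail for other exponentially mixing measures.

## 1. Introduction

Let $M$ be a closed smooth manifold of dimension $d\ge1$. Let $f:M\to M$ be a $C^{1+\alpha}$ map, $0<\alpha\le1$, preserving a probability measure $\mu$. The system is *exponentially mixing* if for each $\beta\in(0,1]$ there are $C,\gamma>0$ such that

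$$|\mu(\varphi\cdot\psi\circ f^n)-\mu(\varphi)\mu(\psi)|\le Ce^{-\gamma n}\|\varphi\|_\beta\|\psi\|_\beta\qquad(n\ge0)\tag{EM}$$

for all $\beta$-Hölder $\varphi,\psi$. By mollification, it is equivalent to require this for a single $C^r$ norm.

We call $\mu$ *smooth* if it has a positive Hölder density. If $f$ is a diffeomorphism, we call $\mu$ an *SRB measure* if its conditional measures on Pesin unstable manifolds are absolutely continuous. Zero Lyapunov exponents are allowed.

### Previous results

Shi [Sh] proved a central limit theorem (CLT) for diagonal flows on homogeneous spaces, with the initial point chosen on a horospherical orbit, and related its variance to a cohomological equation. His proof uses exponential estimates for correlations of *all orders*. The general CLT of Björklund and Gorodnik [BG] also assumes such estimates, as does the Poisson law of [DFL].

Other approaches need additional structure, such as partial hyperbolicity [Do] or a Young tower [Yo, RY]. Gordin's method [Go] applies directly if $\|\psi\|_\beta$ in (EM) can be replaced by $\|\psi\|_\infty$, but that is impossible for a nontrivial invertible system.

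Dolgopyat, Dong, Kanigowski and Nándori [DDKN] asked which implications hold among ten standard ergodic and statistical properties of smooth systems, one of which is (EM). Dolgopyat, Kanigowski and Rodriguez Hertz [DKR] proved that (EM) implies the Bernoulli property for diffeomorphisms preserving a smooth measure. Maldonado [Ma] extended this to SRB measures.

Two properties on the list were still not known to follow from (EM): the CLT and exponential large deviations. Qualitative mixing of all orders follows from [DKR], and has been announced for all invertible mixing systems [OA], but it gives neither property. We prove both.

### Results

Write $S_n=\sum_{j<n}\varphi\circ f^j$. Let $X_n\in C[0,1]$ be the piecewise linear path with $X_n(j/n)=S_j/\sqrt n$.

**Theorem A.** *Assume (EM) and one of the following:*

1. *$\mu$ is absolutely continuous ($f$ may be noninvertible and may have critical points);*
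2. *$f$ is a diffeomorphism and $\mu$ is an SRB measure.*

*Let $\varphi$ be real and Hölder with $\mu(\varphi)=0$, and put*
$$\sigma^2=\mu(\varphi^2)+2\sum_{j\ge1}\mu(\varphi\cdot\varphi\circ f^j).$$
*Then, under $\mu$, $X_n$ converges in law to $\sigma$ times a standard Brownian motion. Moreover, $S_n/\sqrt n\to\mathcal N(0,\sigma^2)$ with convergence of all moments.*

*One has $\sigma=0$ if and only if $\varphi=u-u\circ f$ for some $u\in L^2(\mu)$. In case 1, $\sigma>0$ for some $C^\infty$ observable.*

**Theorem B.** *Assume (EM) and that $\mu$ is smooth. For every continuous $\varphi$ and every $\varepsilon>0$ there are $C,c>0$ such that*
$$\mu\{|S_n/n-\mu(\varphi)|\ge\varepsilon\}\le Ce^{-cn}\qquad(n\ge1).$$

Together with [DKR], these theorems show that for volume-preserving diffeomorphisms exponential mixing implies every other property on the list in [DDKN].

The first part of the next theorem is a nonlinear counterpart of Shi's theorem. Regular points are defined in §3.

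**Theorem C.** *Assume (EM) and that $\mu$ is smooth.*

*(a) Let $f$ be a diffeomorphism. Let $\nu$ be a probability measure that is absolutely continuous on a $C^{1+\beta}$ submanifold $W$, $\beta>0$. Suppose that $\nu$-almost every $x$ is regular and satisfies $T_xW+E^{cs}(x)=T_xM$. Then the convergence of $X_n$ in Theorem A also holds under $\nu$. In particular, it holds for the conditional measure on almost every unstable manifold.*

*(b) For almost every $y$, the point process $\{j\,\mu(B(y,r)):j\ge0,\ f^jx\in B(y,r)\}$, with $x$ distributed by $\mu$, converges as $r\to0$ to the Poisson process of intensity one.*

Some hypothesis on the measure is necessary.

**Theorem D.** *There are a $C^\infty$ surface diffeomorphism, an invariant measure satisfying (EM), and a mean-zero $C^\infty$ observable with $\mu(S_n^2)=n$, such that $S_n/\sqrt n$ does not converge to a normal law.*

We do not obtain a rate in the CLT, and we do not treat noncompact spaces, which [Sh] allows. We also do not decide whether (EM) implies exponential mixing of all orders for smooth measures. The proofs bypass that question.

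### Method

The main tool is a shadowing lemma that nearly preserves volume (§2). It lets us insert exponentially small random kicks into an orbit while barely changing its law, provided the linearized orbit equation has a right inverse of subexponential norm. This proviso holds almost everywhere (§3). After a kick, a function of the whole future becomes a smooth function of one point, and (EM) applies to it. A separate recursion bounds all moments of $S_n$, and Theorem A follows (§4).

For large deviations, an exceptional set of measure $o(1)$ cannot be discarded. We show instead that along *every* orbit the total obstruction to shadowing is at most linear in time. This lets us decouple a definite proportion of any dense family of time blocks (§5).

Shadowing through a right inverse is classical [Pa], and we combine it with Moser's homotopy method [Mo]. The resulting map plays the role of the fake center-stable holonomies of [DKR].

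### Conventions

Embed $M$ in some $\mathbb R^q$ and use Euclidean distances. Let $\pi$ be the nearest-point retraction of a tubular neighbourhood onto $M$. Fix a compactly supported $C^{1+\alpha}$ map $F:\mathbb R^q\to\mathbb R^q$ equal to $f\circ\pi$ near $M$. For $x\in M$, the derivative $DF(x)$ equals $Df_x$ on $T_xM$ and vanishes on the normal space.

Let $\kappa$ be a smooth even probability density supported in the unit ball of $\mathbb R^q$, and put $\kappa_r(z)=r^{-q}\kappa(z/r)$. Unnumbered constants $C,c>0$ may change from line to line.

## 2. A shadowing lemma that nearly preserves volume

Fix $B\ge1$. A *chain* is a tuple $\mathbf F=(F_1,\dots,F_n)$ of $C^1$ maps of $\mathbb R^q$ with
$$\|DF_j\|\le B,\qquad \|DF_j(x)-DF_j(y)\|\le B|x-y|^\alpha .$$
For $\mathbf x=(x_0,\dots,x_n)\in(\mathbb R^q)^{n+1}$ put
$$\Psi_{\mathbf F}(\mathbf x)=\big(x_j-F_j(x_{j-1})\big)_{1\le j\le n}.$$
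Let $\operatorname{orb}_{\mathbf F}x$ be the zero of $\Psi_{\mathbf F}$ with $x_0=x$.

The derivative $\mathcal D=D\Psi_{\mathbf F}(\mathbf x)$ is onto. Let $\Lambda_{\mathbf F}(\mathbf x)$ be the norm of its least-norm right inverse $\mathcal D^*(\mathcal D\mathcal D^*)^{-1}$. Then $1/\Lambda_{\mathbf F}(\mathbf x)$ is the least singular value of $\mathcal D$, so it is a 1-Lipschitz function of $\mathcal D$.

**Lemma 2.1.** *There is $K=K(\alpha,B,q)$ with the following property. Let $L\ge1$ and $0<\eta\le1$, and let $\mathbf F,\mathbf G$ be chains with*
$$\sup_{j,x}|F_j(x)-G_j(x)|\le r:=\Big(\frac{\eta}{2nL}\Big)^K .$$
*Then there is a smooth injective map $\Theta$, defined on a neighbourhood of $\{x:\Lambda_{\mathbf F}(\operatorname{orb}_{\mathbf F}x)\le L\}$, such that*
$$|\operatorname{orb}_{\mathbf G}\Theta x-\operatorname{orb}_{\mathbf F}x|\le\eta,\qquad e^{-\eta}\le\det D\Theta\le e^{\eta}.$$

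*Proof. Step 1: a path of smooth chains.* For $0<s\le1$ let $F_j^s=F_j*\kappa_s$, and likewise for $G_j$. Since $\kappa$ is even,
$$\partial_sF_j^s(x)=-\int\big(DF_j(x-sy)-DF_j(x)\big)y\,\kappa(y)\,dy=O(s^\alpha).$$
The kernels $\nabla\kappa_s$ and $\partial_s\kappa_s$ have integral zero, have $L^1$ norm $O(1/s)$, and are supported in the ball of radius $s$. Hence $D^2F_j^s$ and $\partial_sDF_j^s$ are $O(s^{\alpha-1})$.

Take $0<\tau<\sqrt r$. Join $\mathbf F^\tau$ to $\mathbf F^{\sqrt r}$ by increasing the mollification scale. Continue linearly to $\mathbf G^{\sqrt r}$, and then decrease the scale to reach $\mathbf G^\tau$. Call this piecewise smooth path $\mathbf H^s$.

Let $a(s),b(s),c(s)$ be the suprema over $j$ and $x$ of $\|D^2H_j^s\|$, $|\partial_sH_j^s|$ and $\|\partial_sDH_j^s\|$, and put $m=(1+a)b+c$. On the outer pieces, $m\le Cs^{\alpha-1}$ at scale $s$. On the middle piece, $a\le Cr^{-1/2}$, $b\le r$ and $c\le Cr^{1/2}$. Therefore, uniformly in $\tau$,
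$$\int m\,ds\le Cr^{\alpha/2}.$$

*Step 2: a flow on the space of all sequences.* Write $\Psi_s=\Psi_{\mathbf H^s}$ and $\mathcal D_s=D\Psi_s$. Consider the time-dependent vector field
$$\xi_s=-\mathcal D_s^*(\mathcal D_s\mathcal D_s^*)^{-1}\partial_s\Psi_s .$$
Since $\partial_s\Psi_s+\mathcal D_s\xi_s=0$, the value of $\Psi_s$ is constant along its trajectories. We have
$$\|\mathcal D_s\|\le1+B,\quad\|\nabla\mathcal D_s\|\le a,\quad|\partial_s\Psi_s|\le\sqrt n\,b,\quad\|\partial_s\mathcal D_s\|\le c.$$
Differentiating the formula for $\xi_s$ shows that, wherever $\Lambda_{\mathbf H^s}\le4L$,
$$|\xi_s|+|\operatorname{div}\xi_s|+\|(\partial_s+\xi_s\cdot\nabla)\mathcal D_s\|\le Cn^2L^4m(s).$$
Choose $K$ so that the integral of the right side is at most $\eta/4L$.

Let $O=\{\Lambda_{\mathbf F^\tau}<2L\}$. On a trajectory starting in $O$, the least singular value starts above $1/2L$. As long as it stays above $1/4L$, it changes by at most $1/4L$. By continuity it stays above $1/4L$, and the trajectory exists along the whole path.

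We obtain a diffeomorphism $\tilde\Theta$ from $O$ onto its image. It moves points by at most $\eta/4$ and satisfies $\Psi_{\mathbf G^\tau}\circ\tilde\Theta=\Psi_{\mathbf F^\tau}$. By Liouville's formula its Jacobian lies in $[e^{-\eta},e^\eta]$.

*Step 3: restriction to orbits.* Use the coordinates $(x_0,\Psi_{\mathbf F^\tau})$ in the source and $(x_0,\Psi_{\mathbf G^\tau})$ in the target. Both coordinate changes are global and triangular, with Jacobian one. In these coordinates $\tilde\Theta(x,\mathbf z)=(\Theta_{\mathbf z}(x),\mathbf z)$, so $\det D\Theta_{\mathbf z}$ equals the Jacobian of $\tilde\Theta$. Put $\Theta=\Theta_0$. Then
$$\tilde\Theta(\operatorname{orb}_{\mathbf F^\tau}x)=\operatorname{orb}_{\mathbf G^\tau}\Theta x .$$

As $\tau\to0$ with $n$ fixed, the mollified maps, their derivatives and their orbits converge uniformly. Choose $\tau$ so that mollification moves every orbit of $\mathbf F$ and $\mathbf G$ by at most $\eta/4$, and so that $\operatorname{orb}_{\mathbf F^\tau}x\in O$ whenever $\Lambda_{\mathbf F}(\operatorname{orb}_{\mathbf F}x)\le L$. The lemma follows. ∎

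## 3. Small kicks do not change the law of an orbit

### Tame measures

Let $x\in M$, $x_j=f^jx$, and let $E\subset T_xM$ be a subspace. Define $\Lambda_n(x,E)$ to be the least $\Lambda$ such that, for every $b\in(\mathbb R^q)^{n+1}$, the system
$$v_0-b_0\in E,\qquad v_j-DF(x_{j-1})v_{j-1}=b_j\quad(1\le j\le n)\tag{3.1}$$
has a solution with $|v|\le\Lambda|b|$.

A probability measure $\nu$ is *tame* if it is absolutely continuous on an injectively immersed $C^{1+\beta}$ submanifold $W\subset M$, for some $\beta>0$, and
$$\Lambda_n(x,T_xW)\le e^{o(n)}\quad\text{for $\nu$-almost every }x.$$

For a finite interval $I$ of integers and any points $(x_j)_{j\in I}$ of $\mathbb R^q$, put
$$\mathcal D_Iv=\big(v_{j+1}-DF(x_j)v_j\big)_{j\in I},\qquad Q_I=\mathcal D_I\mathcal D_I^*,\qquad\Lambda_I=\|Q_I^{-1}\|^{1/2}.$$
These become functions on $M$ when we take $x_j=f^jx$.

If $J\subset I$, then $Q_J$ is a principal submatrix of $Q_I$, so $\Lambda_J\le\Lambda_I$. The matrix $\mathcal D_I$ has a unitriangular maximal minor. The Cauchy–Binet formula and Fischer's inequality therefore give
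$$0\le\log\det Q_I\le C|I|,\qquad\det(Q_I+t)\le\det(Q_{I_1}+t)\det(Q_{I_2}+t),\tag{3.2}$$
whenever $t\ge0$ and $I$ is cut into two intervals $I_1,I_2$.

Changing the normal component of $v_0$ does not affect the equations with $j\ge1$ in (3.1). Hence
$$\Lambda_n(x,T_xM)\le1+\Lambda_{[0,n)}(x).\tag{3.3}$$

**Lemma 3.1.** *An ergodic absolutely continuous invariant measure $\mu$ is tame.*

*Proof.* By (3.2), the functions $g_n^t=\log\det(Q_{[0,n)}+t)$ form a nonnegative subadditive sequence for each $t\ge0$. Kingman's theorem gives
$$g_n^t/n\to a(t):=\inf_n\mu(g_n^t)/n\quad\text{almost everywhere.}$$
Interchanging two infima gives $\inf_{t>0}a(t)=a(0)$. Also
$$g_n^t-g_n^0=\log\det\big(1+tQ_{[0,n)}^{-1}\big)\ge\log\big(1+t\Lambda_{[0,n)}^2\big).$$
Thus $\limsup\frac2n\log\Lambda_{[0,n)}\le a(t)-a(0)$ almost everywhere. Let $t\to0$ along a sequence and use (3.3). ∎

This argument is related to the log-Hölder estimate for the density of states in [CS].

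Now let $f$ be a diffeomorphism. Call $x$ *regular* if there is a splitting $T_xM=E^u(x)\oplus E^{cs}(x)$ with
$$\max_{0\le i\le j\le n}\|Df^{j-i}P_i^{cs}\|+\max_{0\le j\le i\le n}\|Df^{j-i}P_i^u\|\le e^{o(n)}.$$
Here $P_i^u,P_i^{cs}$ are the projections of the image splitting at $f^ix$, extended by zero on the normal space.

We use two standard facts, valid for every invariant measure [BP, Ru].

- Almost every point is regular, with $E^u$ and $E^{cs}$ the sums of the Oseledets spaces of positive and nonpositive exponents.
- For almost every $x$, the unstable manifold through $x$ is an injectively immersed $C^{1+\beta}$ submanifold, $\beta>0$, tangent at $x$ to $E^u(x)$.

**Lemma 3.2.** *If $x$ is regular and $E+E^{cs}(x)=T_xM$, then $\Lambda_n(x,E)\le e^{o(n)}$. Consequently an SRB measure is an integral of tame measures.*

*Proof.* Let $b_j^\perp$ be the normal component of $b_j$ at $x_j$, and put
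$$v_j=b_j^\perp+\sum_{0\le i\le j}Df^{j-i}P_i^{cs}b_i-\sum_{j<i\le n}Df^{j-i}P_i^ub_i .$$
This solves the equations with $j\ge1$ in (3.1). It also satisfies $|v|\le e^{o(n)}|b|$ and $v_0-b_0\in T_xM$. Choose $w\in E^{cs}(x)$ with $v_0-b_0-w\in E$ and $|w|\le C(x,E)|v_0-b_0|$. Then $v_j-Df^jw$ is the required solution. For the last assertion, disintegrate the measure along unstable manifolds. ∎

### Kicks

Write $\omega(x)=(x,fx,\dots,f^nx)$. For $\mathbf z=(z_0,\dots,z_n)$, the *kicked orbit* $\omega_{\mathbf z}(x)=(y_0,\dots,y_n)$ is defined by
$$y_0=x+z_0,\qquad y_j=F(y_{j-1})+z_j .$$

A *chart* of $W$ is a local parametrization with $q-\dim W$ dummy variables added. We view it as a submersion $\psi$ into $W$, defined near the closure of an open cube $U\subset\mathbb R^q$, and extend it to a compactly supported $C^{1+\beta}$ map of $\mathbb R^q$. Then
$$\mathbf F_{\mathbf z}=(\psi+z_0,F+z_1,\dots,F+z_n)$$
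is a chain with exponent $\min(\alpha,\beta)$ and with $B$ independent of $n$ and $\mathbf z$. The orbit of $u\in U$ under this chain is $(u,\omega_{\mathbf z}(\psi u))$. Since $D\psi$ is uniformly onto $TW$ on $U$,
$$\Lambda_{\mathbf F_0}(\operatorname{orb}_{\mathbf F_0}u)\le C\big(1+\Lambda_n(\psi u,T_{\psi u}W)\big)\qquad(u\in U).\tag{3.4}$$

**Proposition 3.3.** *Let $\nu$ be tame and let $\varepsilon,\delta>0$. There are $c>0$ and positive measures $\nu^\pm$ on $M$, within $\varepsilon$ of $\nu$ in total variation norm, with the following property. For all large $n$, all $\mathbf z$ with $\max|z_j|\le e^{-\delta n}$, and all Lipschitz $H\ge0$ on $(\mathbb R^q)^{n+1}$,*
$$\nu^-(H\circ\omega)\le\nu^+(H\circ\omega_{\mathbf z})+e^{-cn}\operatorname{Lip}H .$$

*Proof.* After discarding arbitrarily small mass, $\nu$ is a finite sum of measures $\psi_*(\rho\,du)$ with $\rho\in L^1(U)$. It suffices to treat one of them.

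Put $L_n=\eta_n^{-1}=e^{2cn}$, where $4cK<\delta$. For large $n$, Lemma 2.1 applies to $\mathbf F_0$ and $\mathbf F_{\mathbf z}$ with these parameters. Let $G_m$ be the set of $u\in U$ for which the left side of (3.4) is at most $L_n$ for all $n\ge m$. By tameness, $\int_{U\setminus G_m}\rho\to0$.

Choose $0\le\rho'\in C_c(U)$ close to $\rho$ in $L^1$, and put
$$\rho^-=\rho'1_{G_m},\qquad\rho^+=\rho'+\varepsilon'1_U,\qquad\nu^\pm=\psi_*(\rho^\pm du),$$
with $m$ large and $\varepsilon'>0$ small. For large $n$, uniform continuity gives $e^{\eta_n}\rho^-(u)\le\rho^+(\Theta u)$ on $G_m$. Also
$$H(\omega(\psi u))\le H(\omega_{\mathbf z}(\psi\Theta u))+\eta_n\operatorname{Lip}H .$$
Integrate against $\rho^-du$ and change variables by $\Theta$. ∎

Call a sequence of functions $H_n$ on $(\mathbb R^q)^{n+1}$ *admissible* if it is uniformly bounded and $\operatorname{Lip}H_n\le e^{o(n)}$.

**Corollary 3.4.** *Let $\mu$ be as in Theorem A, let $H_n$ be admissible, and let $\delta>0$. Let $\mathbf z=\mathbf z(n)$ be random, independent of $x$, with $\max|z_j|\le e^{-\delta n}$. Then*
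$$\mu(H_n\circ\omega)-\mathbb E\,\mu(H_n\circ\omega_{\mathbf z})\to0 .$$

*Proof.* By linearity assume $0\le H_n\le1$. For a tame measure, apply Proposition 3.3 to $H_n$ and to $1-H_n$, and let $\varepsilon\to0$. Since (EM) implies ergodicity, Lemmas 3.1 and 3.2 show that $\mu$ is an integral of tame measures. Bounded convergence finishes the proof. ∎

## 4. Proof of Theorem A

### Asymptotic independence

**Proposition 4.1.** *Let $\mu$ be as in Theorem A and let $0<a<b<1$. Let $U_n,V_n$ be admissible. Suppose $U_n$ depends only on the coordinates $j\le an$, and $V_n$ only on the coordinates $j\ge bn$. Then $\operatorname{Cov}_\mu(U_n\circ\omega,V_n\circ\omega)\to0$.*

*Proof.* We may assume both functions are real and bounded by $1$. Fix an integer $N$. Choose times $t_1<\dots<t_N$ in $(an,bn)$ that are at least $\theta n$ apart, where $\theta=(b-a)/4N$. Let $r=e^{-\delta n}$ with $2\delta<\gamma\theta$, where $\gamma$ is the rate in (EM) for $\beta=1$. Define
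$$\Phi_i(y)=\int V_n\big((F^{j-t_i}(y+z))_{bn\le j\le n}\big)\,\kappa_r(z)\,dz .$$
This is the convolution of $\kappa_r$ with a function bounded by $1$. So $|\Phi_i|\le1$ and $\operatorname{Lip}\Phi_i\le C/r$.

Apply Corollary 3.4 to $U_nV_n$ and to $V_n$, with a single kick of density $\kappa_r$ at time $t_i$. For each $i$ this gives
$$\operatorname{Cov}(U_n\circ\omega,V_n\circ\omega)=\operatorname{Cov}(U_n\circ\omega,\Phi_i\circ f^{t_i})+o(1).$$
By (EM),
$$\operatorname{Var}\Big(\frac1N\sum_i\Phi_i\circ f^{t_i}\Big)\le\frac1N+Cr^{-2}e^{-\gamma\theta n}=\frac1N+o(1).$$
Average the covariance identity over $i$ and use Cauchy–Schwarz. We get $\limsup_n|\operatorname{Cov}(U_n\circ\omega,V_n\circ\omega)|\le N^{-1/2}$, and $N$ is arbitrary. ∎

### Moments

**Proposition 4.2.** *Let $\mu$ be any invariant measure satisfying (EM), and let $\varphi$ be Hölder with mean zero. Then $\|S_n\|_p\le C_p\sqrt n$ for every $p<\infty$.*

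*Proof.* By (EM), $\mu(S_n^2)=n\sigma^2+O(1)$. Assume the bound for some $p\ge2$. We prove it for $2p$.

Since $f$ is Lipschitz, the Hölder norm of $|S_m|^p$ grows at most exponentially in $m$. Put $T_i=S_m\circ f^{im}$. By (EM) there is an integer $R$, independent of $m$, such that
$$\mu(|T_iT_j|^p)\le\mu(|S_m|^p)^2+C\le Cm^p\qquad(|i-j|\ge R).$$

Let $A\ge2$ be an integer, so that $S_{Am}=\sum_{i<A}T_i$. Compare each term with a term of largest absolute value. This gives the pointwise bound
$$|S_{Am}|\le2R\max_i|T_i|+A\max_{|i-j|\ge R}|T_iT_j|^{1/2}.$$
Take $L^{2p}$ norms, bounding the $2p$-th power of each maximum by a sum:
$$\|S_{Am}\|_{2p}\le2RA^{1/2p}\|S_m\|_{2p}+C_A\sqrt m .$$
Thus $a_m=\|S_m\|_{2p}/\sqrt m$ satisfies $a_{Am}\le2RA^{-1/4}a_m+C_A$. Choose $A$ with $2RA^{-1/4}\le1/2$. Then $a_{A^k}$ is bounded in $k$. For general $n$, expand $n$ in base $A$ and use the triangle inequality. ∎

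### Conclusion

Proposition 4.2 gives $\mu(|X_n(t)-X_n(s)|^4)\le C|t-s|^2$. By Kolmogorov's criterion, $X_n$ is tight in $C[0,1]$. Let $X$ be a subsequential limit. By uniform integrability, $X(t)$ has mean zero and variance $\sigma^2t$.

Extend $\varphi$ to a bounded Hölder function on $\mathbb R^q$ and mollify it. This gives functions $\varphi_n$ with
$$\|\varphi-\varphi_n\|_\infty\le1/n,\qquad\operatorname{Lip}\varphi_n\le Cn^C.\tag{4.1}$$
Replacing $\varphi$ by $\varphi_n$ changes $X_n$ uniformly by $o(1)$. After this replacement, the exponential of $i$ times any real linear combination of increments of $X_n$ is admissible.

Proposition 4.1 and induction show that increments of $X$ over disjoint closed intervals are jointly independent. By continuity, $X$ has independent increments. A continuous process with independent increments, mean zero and variance $\sigma^2t$ is $\sigma$ times a Brownian motion [Bi, Theorem 19.1]. This proves the invariance principle. Proposition 4.2 then gives convergence of moments.

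The variance criterion is classical. If $\sigma=0$, then $S_n$ is bounded in $L^2$. Any weak limit point $u$ of $\frac1n\sum_{m\le n}S_m$ then satisfies $u-u\circ f=\varphi$. The converse is immediate.

Finally, let $\mu$ be absolutely continuous. Take a smooth bump function $\chi\ge0$ of radius $r$ at a Lebesgue point where the density is positive. Then $\mu(\chi)$ and $\mu(\chi^2)$ are comparable to $r^d$. Every covariance of $\chi$ with an iterate is at least $-\mu(\chi)^2$. With $J=\log^2r$, the observable $\chi-\mu(\chi)$ therefore has
$$\sigma^2\ge\mu(\chi^2)-(2J+1)\mu(\chi)^2-Cr^{-2}e^{-\gamma J},$$
which is positive for small $r$. ∎

## 5. Proof of Theorem B

In this section $\mu$ satisfies (EM) and has a positive $\beta$-Hölder density. Distances between finite sequences are measured by $\max_j|x_j-y_j|$, and $x_I$ denotes $(f^jx)_{j\in I}$.

### Decoupling without an additive error

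**Lemma 5.1.** *There is $C$ such that the following holds for all small $r$, all integers $g\ge C\log(1/r)$ and all $x\in M$. If $z,z'$ are independent with density $\kappa_r$, then the law of $\pi(F^g(x+z)+z')$ is at most $(1+Cr^\beta)\mu$.*

*Proof.* Let $p_r(x,\cdot)$ be the density of $\pi(x+z)$ with respect to $\mu$. It is obtained by integrating $\kappa_r(\cdot-x)$ over normal fibres against a smooth Jacobian, and dividing by the density of $\mu$. So its $\beta$-Hölder norm in either variable is $O(r^{-q-1})$.

We have $F^g(x+z)=f^g\pi(x+z)$. By (EM), the law in question therefore has density
$$\int p_r(x,w)\,p_r(f^gw,y)\,d\mu(w)=\int p_r(w,y)\,d\mu(w)+O(r^{-2q-2}e^{-\gamma g})$$
at $y$. The error is $O(r)$ if $C$ is large.

The main term is the density of $\pi(w+z)$ when $w$ has law $\mu$. For $|z|\le r$, the map $w\mapsto\pi(w+z)$ is a diffeomorphism of $M$ at $C^1$ distance $O(r)$ from the identity. Hence the main term is $1+O(r^\beta)$. ∎

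**Lemma 5.2.** *There is $C_1\ge1$ with the following property. Let $I\subset\mathbb Z_{\ge0}$ consist of an interval $I_1$, then a gap of $g$ integers, then an interval $I_2$. Let $L\ge1$ and $0<\eta\le1$, and suppose $g\ge C_1\log(2|I|L/\eta)$. Then for all closed sets $\mathcal A_i\subset(\mathbb R^q)^{I_i}$,*
$$\mu\{\Lambda_I\le L,\ x_{I_1}\in\mathcal A_1,\ x_{I_2}\in\mathcal A_2\}\le C_1\prod_{i=1}^2\mu\{\operatorname{dist}(x_{I_i},\mathcal A_i)\le\eta\}.$$

*Proof.* By invariance take $I=[0,n)$. At the cost of enlarging $C_1$, we may assume that $\eta$ is smaller than any fixed constant.

Fix finitely many charts $(\psi,U)$ of $M$ and cubes $U'\Subset U$ whose images cover $M$. Then
$$\mu\le C\sum\psi_*(\mathrm{Leb}|_{U'}),\qquad \psi_*(\mathrm{Leb}|_U)\le C\mu .$$
By (3.3) and (3.4), Lemma 2.1 applies in each chart, on the set $\{\Lambda_I\le L\}$, to kicks of size at most $r=(\eta/CnL)^K$. It moves points of $U'$ into $U$. So, for every such $\mathbf z$, the left side of the claimed inequality is at most
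$$C\,\mu\{x:\operatorname{dist}(\omega_{\mathbf z}(x)|_{I_i},\mathcal A_i)\le\eta\text{ for }i=1,2\}.$$

Average over two independent kicks of density $\kappa_r$, placed at the first and last times of the gap. The condition on $I_1$ does not involve the kicks. If $C_1$ is large, Lemma 5.1 applies. For each $x$, the condition on $I_2$ then has probability at most $2\mu\{\operatorname{dist}(x_{I_2},\mathcal A_2)\le\eta\}$. ∎

### A bound valid along every orbit

Put $h_I=\log\big(|I|\max(1,\Lambda_I)\big)$. It increases with $I$. By Lemma 5.2, it measures the gap needed for decoupling inside $I$. Say that an integer $t$ *cuts* $I$ if $t-1,t\in I$.

**Lemma 5.3.** *There is $C$ such that for every sequence $(x_j)_{0\le j<n}$ there are weights $w_1,\dots,w_{n-1}\ge0$ with*
$$\sum_tw_t\le Cn,\qquad h_J\le\max\{w_t:t\text{ cuts }J\}$$
*for every interval $J\subset[0,n)$ with $|J|\ge2$.*

*Proof.* For a cut of $I$ into $I_1,I_2$, define the defect
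$$\Delta=\log\det Q_{I_1}+\log\det Q_{I_2}-\log\det Q_I .$$
It is nonnegative by (3.2). We claim that if $\Lambda_I\ge|I|\ge2$, then some cut has $\Delta\ge\log\Lambda_I$.

For any interval $J$ and any $\zeta\in(\mathbb R^q)^J$, the last component of $\mathcal D_J^*\zeta$ is $\zeta_{\max J}$. Hence
$$\langle Q_J\zeta,\zeta\rangle\ge|\zeta_{\max J}|^2.\tag{5.1}$$
Let $\zeta$ be a unit vector with $\langle Q_I\zeta,\zeta\rangle=\Lambda_I^{-2}$, and choose $j$ with $|\zeta_j|^2\ge1/|I|$. By (5.1), $j\ne\max I$. Cut $I$ just after $j$, and let $\zeta'$ be the restriction of $\zeta$ to the left piece $I_1$.

Let $\Sigma$ be the Schur complement of $Q_{I_2}$ in $Q_I$. Then $0<\Sigma\le Q_{I_1}$ and $\det Q_I=\det\Sigma\,\det Q_{I_2}$. Moreover, $\langle\Sigma\zeta',\zeta'\rangle$ is the minimum of the form $Q_I$ over all extensions of $\zeta'$. Thus
$$\langle\Sigma\zeta',\zeta'\rangle\le\Lambda_I^{-2},\qquad\text{whereas}\qquad\langle Q_{I_1}\zeta',\zeta'\rangle\ge1/|I|$$
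by (5.1). So all eigenvalues of $Q_{I_1}^{-1/2}\Sigma Q_{I_1}^{-1/2}$ lie in $(0,1]$, and one is at most $|I|\Lambda_I^{-2}\le\Lambda_I^{-1}$. Their product is $e^{-\Delta}$, which proves the claim.

Now cut $[0,n)$ recursively into singletons.

- If $\Lambda_I\ge|I|$, use the cut just found. Then $h_I\le2\Delta$.
- Otherwise bisect $I$ as evenly as possible. Then $h_I\le2\log|I|$.

When $I$ is cut at $t$, put $w_t=h_I$.

The defects telescope, so their sum is at most $\sum_j\log\det Q_{\{j\}}\le Cn$. Each half of a bisected interval has at most two thirds of its length. Hence the bisected intervals with length in $[(3/2)^k,(3/2)^{k+1})$ are pairwise disjoint. All bisected intervals together contribute at most $Cn\sum_k(k+1)(2/3)^k$. This proves $\sum w_t\le Cn$.

Finally, given $J$, let $I$ be the smallest interval of the recursion that contains $J$. Its cut $t$ also cuts $J$, and $h_J\le h_I=w_t$. ∎

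Divide $[0,N\ell)$ into $N$ *blocks* of length $\ell$. For a nonempty set $Z$ of blocks, let $I(Z)$ be the smallest interval containing them. Let $g(Z)$ be the largest number of integers between two successive blocks of $Z$, with $g(Z)=0$ for a single block. A *run* of $Z$ is a set of successive elements of $Z$.

Given a constant $C_2$, call $Z$ *separated* for a sequence $(x_j)$ if
$$g(Z')\ge C_2\,h_{I(Z')}\quad\text{for every run $Z'$ of $Z$ with at least two blocks.}$$
This is an orbit-dependent version of the Cantor-type blocking in [MPR].

**Lemma 5.4.** *Given $C_2$ and $\varepsilon>0$, there is $\theta>0$, independent of $N$, $\ell$ and the sequence, such that every set $Z$ of at least $\varepsilon N$ blocks has a separated subset of at least $\theta N$ blocks.*

*Proof.* Take the weights of Lemma 5.3. For each block boundary $k\ell$, $0<k<N$, put
$$m_k=\Big\lceil\frac{C_2}{\ell}\sum_{|t-k\ell|<\ell}w_t\Big\rceil .$$
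Then $\sum_km_k\le C_3N$, with $C_3$ independent of $N$, $\ell$ and the sequence. Independently for each $k$, toss a fair coin and delete either the $m_k$ blocks just left of $k\ell$ or the $m_k$ blocks just right of it. Blocks outside $[0,N\ell)$ are ignored.

A block that could be deleted by exactly $s$ of the coins survives with probability $2^{-s}$. The sum of $s$ over all blocks is at most $2C_3N$. By Jensen's inequality, the expected number of survivors in $Z$ is at least
$$|Z|\,2^{-2C_3N/|Z|}\ge\varepsilon2^{-2C_3/\varepsilon}N=:\theta N .$$

It remains to check that the survivors in $Z$ are always separated. Let $Z'$ be a run of at least two of them. Some $t$ cuts $I(Z')$ and has $w_t\ge h_{I(Z')}$. Some boundary $k\ell$ with $|t-k\ell|<\ell$ also cuts $I(Z')$. Both end blocks of $Z'$ survived, so the stretch deleted at $k\ell$ lies between them. Hence $g(Z')\ge m_k\ell\ge C_2h_{I(Z')}$. ∎

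### Conclusion

By uniform approximation and scaling, assume that $\mu(\varphi)=0$ and that $\varphi$ is defined on $\mathbb R^q$ with $|\varphi|\le1$ and $\operatorname{Lip}\varphi\le1$. Fix $\varepsilon\in(0,1)$. Call a block $J$ *bad* if $|\sum_{j\in J}\varphi(x_j)|\ge2\varepsilon\ell$. Put
$$p=\mu\{|S_\ell|\ge\varepsilon\ell\}.$$
By Chebyshev's inequality, $p\to0$ as $\ell\to\infty$.

Let $\mathcal A(Z)\subset(\mathbb R^q)^{I(Z)}$ be the closed set of sequences for which $Z$ is separated and all its blocks are bad. Let $B\ge1$ bound the Hölder constant of $DF$, and put
$$c_0=\min\big(\varepsilon,(2B)^{-1/\alpha}\big),\qquad\eta(Z)=\frac{c_0}{|I(Z)|}\,e^{-g(Z)/(\alpha C_2)}.$$
We claim that if $C_2$ is large enough, independently of $\ell$ and $N$, then
$$\mu\{\operatorname{dist}(x_{I(Z)},\mathcal A(Z))\le\eta(Z)\}\le C_1^{|Z|-1}p^{|Z|}.\tag{5.2}$$

We use induction on $|Z|$. For one block, (5.2) holds because $\eta(Z)\le\varepsilon$.

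Let $|Z|\ge2$, and assume that $\mathcal A(Z)$ is nonempty. Put $I=I(Z)$ and $h=g(Z)/C_2$. Separation gives $2\le|I|\le e^h$, and $\Lambda_I\le e^h$ on $\mathcal A(Z)$. Moving a sequence by $\eta(Z)$ changes $\mathcal D_I$ by at most $B\eta(Z)^\alpha\le e^{-h}/2$. Therefore $\Lambda_I\le2e^h$ on the event in (5.2).

Split $Z$ at a largest gap into runs $Z_1,Z_2$. Sequences in $\mathcal A(Z)$ restrict to sequences in $\mathcal A(Z_i)$. Apply Lemma 5.2 with $L=2e^h$, with $\eta=\eta(Z)/|I|$, and with $\mathcal A_i$ the closed $\eta(Z)$-neighbourhood of $\mathcal A(Z_i)$. Since $h\ge\log2$, its hypothesis holds for large $C_2$:
$$C_1\log(2|I|L/\eta)\le C_1\big((4+1/\alpha)h+\log(4/c_0)\big)\le C_2h=g(Z).$$
Also $\eta(Z)+\eta\le\eta(Z_i)$, because $g(Z_i)\le g(Z)$ and $|I(Z_i)|\le|I|-1$. The induction hypothesis for $Z_1$ and $Z_2$ now gives (5.2).

If $|S_{N\ell}(x)|\ge3\varepsilon N\ell$, then at least $\varepsilon N$ blocks are bad. By Lemma 5.4, $x_{I(Z)}\in\mathcal A(Z)$ for some $Z$ with $|Z|\ge\theta N$. Since $\theta$ does not depend on $\ell$, we can fix $\ell$ with $(C_1p)^\theta\le1/4$. Summing (5.2) over the at most $2^N$ choices of $Z$ gives
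$$\mu\{|S_{N\ell}|\ge3\varepsilon N\ell\}\le2^{-N}.$$
An incomplete last block changes $S_n$ by at most $\ell$, and $\varepsilon$ was arbitrary. Theorem B follows. ∎

## 6. Proof of Theorem C

### Part (a)

By Lemma 3.2, $\nu$ is tame. Fix $b,\varepsilon\in(0,1)$. Apply Proposition 3.3 with independent kicks of density $\kappa_r$ at times $0$ and $\lceil bn\rceil-1$. Here $r=e^{-\delta n}$, with $\delta$ so small that Lemma 5.1 applies. For large $n$, and every Lipschitz $V\ge0$ depending only on the coordinates $bn\le j\le n$, we obtain
$$\nu^-(V\circ\omega)\le(1+2\varepsilon)\,\mu(V\circ\omega)+e^{-cn}\operatorname{Lip}V.\tag{6.1}$$

Let $V_n$ be an admissible sequence of such functions with values in $[0,1]$. Apply (6.1) to $V_n$ and $1-V_n$, and let $\varepsilon\to0$. This shows that $\nu(V_n\circ\omega)-\mu(V_n\circ\omega)\to0$. Now use (4.1) and bounded Lipschitz functionals on $C[0,1]$. For each $b\in(0,1)$, the process $X_n(\max(t,b))-X_n(b)$ has the same limit law under $\nu$ as under $\mu$.

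It remains to control the initial segment. Proposition 4.2 and a dyadic decomposition give
$$\Big\|\max_{j\le m}|S_j|\Big\|_{L^4(\mu)}\le C\sum_{2^k\le m}(m/2^k)^{1/4}2^{k/2}\le C\sqrt m .$$
Use (6.1) with $b=1/2$, $n=2m$ and $V=\max_{m\le j\le2m}|\sum_{m\le i<j}\varphi_m(x_i)|$. This yields
$$\nu^-\Big(\max_{m\le j\le2m}|S_j-S_m|\Big)\le C_\varepsilon\sqrt m\qquad(m\ge1).$$
Summing over dyadic scales gives $\nu^-(\max_{j\le m}|S_j|)\le C_\varepsilon\sqrt m$. Hence, for all $b\in(0,1)$ and $\lambda>0$,
$$\limsup_n\,\nu\Big\{\sup_{t\le b}|X_n(t)|>\lambda\Big\}\le\varepsilon+C_\varepsilon\sqrt b/\lambda .$$
Let $b\to0$ and then $\varepsilon\to0$. The initial segment is negligible, which proves (a). ∎

### Part (b)

We first exclude short returns, by an argument in the spirit of [Sa]. Cover $M$ by $O(s^{-d})$ balls of radius $s$ and apply (EM) to bump functions around them. This gives
$$\mu\{|f^mx-x|\le s\}\le Cs^d+Cs^{-d-2}e^{-\gamma m}.$$
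Let $e^\lambda\ge2$ be a Lipschitz constant of $f$, and put $m_0=\lfloor\log(1/r)/8\lambda\rfloor$. Given $j\ge1$, take $m=j$ if $j\ge m_0$. Otherwise take a multiple $m$ of $j$ in $[m_0,2m_0]$, and note that $me^{\lambda m}r\le\sqrt r$. In both cases $|f^jx-x|\le r$ implies $|f^mx-x|\le\sqrt r$. Taking $s$ to be a small power of $r$, we get
$$\mu\{|f^jx-x|\le r\}\le Cr^c\quad\text{uniformly in }j\ge1.$$

By the Borel–Cantelli lemma along dyadic radii, almost every point belongs to one of the sets
$$G_\rho=\{x:|f^jx-x|>2r\text{ for all }r\le\rho\text{ and }1\le j\le\log^2r\},\qquad \rho\in\mathbb Q_{>0}.$$
So almost every $y$ is a density point of some $G_\rho$. Fix such a $y$ and put $B_r=B(y,r)$. Choose $\chi_r$ with $1_{B_r}\le\chi_r\le1_{B(y,r+r^2)}$ and $\operatorname{Lip}\chi_r\le Cr^{-2}$. Then
$$\mu(\chi_r)\sim\mu(B_r)\sim\mu(B_r\cap G_\rho)\asymp r^d .$$

For an interval $I\subset[0,T]$, let $N(I)$ count the visits to $B_r$ at times $j$ with $j\mu(B_r)\in I$. Define $N^\circ(I)$ and $N^\chi(I)$ by replacing $1_{B_r}$ with $1_{B_r\cap G_\rho}$ and with $\chi_r$. The three counts differ by $o(1)$ in $L^1$, and their means tend to the length $|I|$.

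Visits to $B_r\cap G_\rho$ are more than $\log^2r$ apart. Applying (EM) to $\chi_r$ gives $\mu(N^\circ(N^\circ-1))\le|I|^2+o(1)$. For $|z|=1$ and integers $k\ge0$ we have $|z^k-1-k(z-1)|\le2k(k-1)$. Therefore
$$\mu\big(e^{i\theta N(I)}\big)=1+(e^{i\theta}-1)|I|+O(|I|^2)+o(1).\tag{6.2}$$

With $n=\lceil T/\mu(B_r)\rceil$, the functions $e^{i\theta N^\chi(I)}$ are admissible. Proposition 4.1 holds equally along subsequences. So the counts over disjoint closed intervals are asymptotically jointly independent. Removing short gaps extends this to adjacent intervals.

Given disjoint intervals $I_1,\dots,I_k$, subdivide them, multiply the estimates (6.2), and let the mesh tend to zero. The joint characteristic function of the $N(I_l)$ tends to $\exp\sum_l(e^{i\theta_l}-1)|I_l|$. This proves (b). ∎

## 7. Proof of Theorem D

We insert parity checks at sparse scales, in the tradition of pairwise independent counterexamples to the CLT [Br].

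Let $Y_j$ be the coordinates on $\{\pm1\}^{\mathbb Z}$, and put $S_N=\sum_{0\le j<N}Y_j$. Call a stationary law *good* if it is invariant under $Y\mapsto-Y$, its coordinates are pairwise independent, and it has the following property:

(W) The restrictions of $Y$ to intervals $I,J$ are independent whenever $\operatorname{dist}(I,J)\ge100\max(|I|,|J|)$.

**One step of the construction.** Let $P$ be good and $m$-dependent, with expectation $E$. Let $n\ge10m$ be large and odd. For $s\in\mathbb Z$ define four blocks and a sign:
$$B_{s,i}=[s+2in,\,s+(2i+1)n)\quad(0\le i\le3),\qquad\chi_s=\prod_{i=0}^3\operatorname{sign}\sum_{j\in B_{s,i}}Y_j .$$
Select integers independently with probability $1/n$. Call a selected integer a *marker* if no other selected integer is at distance less than $8n$. Each integer is a marker with the same probability, which is at least $e^{-17}/n$. All blocks of all markers are at mutual distance greater than $n$.

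Let $u$ be a function of a finite set $A$ of coordinates, and let $T$ be a finite set of markers. By symmetry and $m$-dependence,
$$E\Big[u\prod_{s\in T}\chi_s\Big]=0\quad\text{unless every block of every }s\in T\text{ is within distance }m\text{ of }A.\tag{7.1}$$
So the product of $1+\chi_s\ge0$ over all markers, applied to $P$, defines a probability measure: its finite partial products stabilize on each cylinder. Let $P'$ be the average of this measure over the markers. It is stationary and symmetric.

An interval of length at most $n/2$ is within distance $m$ of at most one marker block. By (7.1), $P'$ and $P$ agree on any union of two such intervals.

Next, $P'$ is $30n$-dependent. Indeed, for functions of $(-\infty,0]$ and of $(30n,\infty)$, only markers $s\le m$ and $s\ge28n$, respectively, contribute. These two families of markers are independent, and the coordinates involved on the two sides are more than $m$ apart.

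These two facts show that $P'$ is good. Property (W) follows from the first if $\max(|I|,|J|)\le n/2$, and from the second otherwise.

**The fourth moment increases.** Put $N=280n$. Four sites are near at most four marker blocks, so (7.1) gives
$$E'S_N^4-ES_N^4=\mathbb P(0\text{ is a marker})\sum_sE[S_N^4\chi_s].$$
Let $B_{s,i}^+$ be the $m$-neighbourhood of $B_{s,i}$. A monomial contributes only if it has one site in each $B_{s,i}^+$. Thus $E[S_N^4\chi_s]=24\prod_ie_{s,i}$, where
$$e_{s,i}=E\Big[\Big(\operatorname{sign}\sum_{j\in B_{s,i}}Y_j\Big)\sum_{j\in B_{s,i}^+\cap[0,N)}Y_j\Big].$$
Pairwise independence gives $|e_{s,i}|\le\sqrt{2n}$.

Bounded stationary $m$-dependent sequences satisfy the CLT with convergence of moments. So $E|S_n|\sim\sqrt{2n/\pi}$ and $ES_N^4\sim3N^2$ as $n\to\infty$. If $B_{s,i}^+\subset[0,N)$, then $e_{s,i}\ge E|S_n|-2m\ge\sqrt n/2$.

All four neighbourhoods lie in $[0,N)$ for at least $272n$ values of $s$. At most $4n$ other values contribute. Hence
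$$\sum_sE[S_N^4\chi_s]\ge24\Big(272n\cdot\frac{n^2}{16}-4n\cdot4n^2\Big)=24n^3 .$$
It follows that $E'S_N^4\ge(3+c)N^2$ for all large odd $n$, with an absolute constant $c>0$.

**The limit.** Start from independent fair signs and iterate, choosing $n_{k+1}\ge2N_k$. The laws stabilize on cylinders, and later steps do not change the law on $[0,N_k)$. The limit $\mu$ is good and satisfies
$$\mu(S_N^2)=N\quad\text{for all }N,\qquad\mu(S_{N_k}^4)\ge(3+c)N_k^2\quad\text{for all }k.$$
A Hölder function is exponentially close to a function of the coordinates in $[-n/300,n/300]$. So (W) gives exponential mixing for Hölder functions on the shift.

Transport $\mu$ to a Smale horseshoe of a $C^\infty$ surface diffeomorphism by the Hölder coding map. The image satisfies (EM), and $Y_0$ extends to a $C^\infty$ observable. By Proposition 4.2, $S_N^4/N^2$ is uniformly integrable. A normal limit of $S_N/\sqrt N$ would therefore have mean $0$, variance $1$ and fourth moment at least $3+c$. This is impossible. ∎
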